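\documentclass{amsproc}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bi}{\mathbf i}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{tm}{Theorem}[section]
\newtheorem{df}{Definition}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rk}{Remark}[section]
\newtheorem{ap}{Assumption}[section]
\allowdisplaybreaks[4]

\begin{document}

\title[Non-equilibrium dynamics of NLSEs on the line]
{Non-equilibrium Dynamics of the Nonlinear Schr\"odinger Equation on the Line: Tail Estimates, Well-posedness and Quasi-invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35Q55; Secondary 35R60, 37K99, 60H30, 82C05}
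\keywords{nonlinear Schr\"odinger equation, infinite volume, local Gibbs state, domain wall, tail estimate, quasi-invariance.}

\begin{abstract}
We construct the dynamics of the defocusing nonlinear Schr\"odinger equation on the real line, with power $3\le p\le 5$, for thermal initial data out of equilibrium. The data are drawn from local Gibbs states whose chemical potential profile is bounded, has a fixed sign and has square integrable increments. The main example is the domain wall joining two half-lines of different densities at the same temperature. This state is not invariant, it is singular with respect to every translation invariant measure, and its samples are unbounded and as rough as Brownian motion.
We first prove tail and concentration estimates that are uniform in the profile. Combining them with the local conservation of mass, we bound the density of the transported state in every $L^q$, $q<\infty$, independently of the volume. It follows that almost every datum has a unique global solution and that the local Gibbs state is quasi-invariant. For a domain wall, the relative entropy grows at most linearly in time. This takes the infinite-volume theory of [J. Bourgain, Comm. Math. Phys. 210 (2000), 605--620] and [B. Bringmann and G. Staffilani, arXiv:2505.22478] beyond invariant measures, for the same range of powers.
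\end{abstract}

\maketitle

\section{Introduction}

We study the defocusing nonlinear Schr\"odinger equation (NLSE) on the line, a classical field model for the one-dimensional Bose gas:
\begin{align}\label{NLS}
\bi\partial_t u+\partial_x^2u=F(u),\qquad u(0)=\varphi,
\end{align}
where $F(z)=|z|^{p-1}z$ and $3\le p\le5$. The datum $\varphi$ is random, with formal law
\begin{align}\label{formal}
\nu(d\varphi)=Z^{-1}\exp\Big(-\int_\R\Big[\frac12|\varphi'|^2+\frac{1+h(x)}2|\varphi|^2+\frac{|\varphi|^{p+1}}{p+1}\Big]dx\Big)d\varphi .
\end{align}
Up to its sign, the bounded function $h\ge0$ is a chemical potential. For constant $h$, \eqref{formal} is a Gibbs measure. Otherwise it is called a local Gibbs state. The basic example is the \emph{domain wall}
\begin{align}\label{wall}
h=b_-\ \text{ on }(-\infty,0),\qquad h=b_+\ \text{ on }(0,\infty),\qquad b_\pm\ge0,\quad b_-\neq b_+ .
\end{align}

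The equilibrium problem has a long history. On the circle, the Gibbs measure was studied in \cite{LRS88} and its invariance was proved in \cite{B94}. On the line, Bourgain \cite{B00} constructed the invariant dynamics for $p=3$, and Bringmann and Staffilani \cite{BS25} reached $3\le p\le5$. We refer to \cite{KMV20,FKV24} for the KdV and modified KdV equations. All these works use an invariant measure to bound the solution at later times. There is also a deterministic theory for non-decaying data, see \cite{DSS20} and the recent global results \cite{Kl26,KWXZ26} for the cubic equation. To our knowledge it does not reach data that are both unbounded and of Brownian regularity. The lack of a deterministic result for such data is pointed out in \cite[Section 1.2]{BS25}.

Our motivation comes from non-equilibrium statistical mechanics. Joining two half-lines prepared in different equilibria is the standard setting for the study of transport (see, e.g., \cite{BD16,CDV18}), and local Gibbs states are the usual initial conditions of hydrodynamic limits \cite{OVY93}. The first question about such a state is whether its time evolution exists and is unique. For anharmonic lattices and particle systems, classical answers are given in \cite{LLL77,FD77}. They rely on the local energy, which is infinite for samples of \eqref{formal}. The equilibrium theory does not answer the question either, because a domain wall is singular with respect to every Gibbs measure. Nor can one glue two equilibrium solutions, since \eqref{NLS} has infinite speed of propagation. As far as we know, the question has remained open for \eqref{NLS}, even when $p=3$.

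In this paper, we answer it for every bounded profile $h\ge 0$ such that
\begin{align}\label{modulus}
\omega_h(T):=\sup_{|y|\le T}\|h(\cdot+y)-h\|_{L^2(\R)}
\end{align}
is finite. This covers profiles of bounded variation, in particular \eqref{wall}, and profiles with $h'\in L^2(\R)$, which need not have limits at infinity. The idea is to compare the evolved state with the initial state rather than with an equilibrium. Since mass is locally conserved, entropy is produced only where $h$ varies. We cut off $h$ at a large distance and split it into its average at scale $T$ and a remainder. The average is controlled by the mass current and the remainder by a concentration inequality (see Section 2). This yields a bound $\exp(C\omega_h(T)^2)$ for the density of the evolved state up to time $T$, which does not deteriorate as the cutoff is removed (see Section 3). The equilibrium tail estimates then hold at all times, and a truncated Gronwall argument gives uniqueness (see Section 4). The main results are Theorems \ref{tm-main} and \ref{tm-noneq}.

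Several tools come from earlier work. The equilibrium process and its tail estimate are quoted from \cite{BS25}, and the difference estimate of Section 4 is a version of the one in \cite{B00,BS25}. The self-improving inequality in Section 3 follows Cruzeiro's method \cite{Cr83} (see also \cite{AF09}). Quasi-invariance for Hamiltonian PDEs in finite volume goes back to \cite{Tz15}. The relation between the density and the exchanged conserved quantity is familiar from fluctuation theorems \cite{JW04}.

Our results can be summarized in three points.
\begin{itemize}
\item We prove almost sure global existence and uniqueness for \eqref{NLS} with data from local Gibbs states, including the domain wall.
\item We show that these states are quasi-invariant, with densities in every $L^q$, $q<\infty$, and that none of them is invariant unless $h$ is constant.
\item We bound the relative entropy by $C(1+|t|)$ for a domain wall, and by $C(1+t^2)/L$ for a profile varying at scale $L$.
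\end{itemize}
States with different temperatures or different mean velocities at the two ends are not covered (see Remark \ref{rk-open}).

\section{Local Gibbs states: Tail estimates and concentration estimates}

This section fixes the notation and proves the estimates on the initial state. All of them are uniform over compactly supported profiles $h\ge0$. Constants $C,c>0$ may depend on $p$ and may change from line to line.

\subsection{Preliminaries}

We identify $\C$ with $\R^2$ and give $C(\R;\C)$ and $C(\R^2;\C)$ the topology of locally uniform convergence. We write $\<x\>=(1+x^2)^{1/2}$, $\ell(x)=\log(e+|x|)$ and $q'=q/(q-1)$. With $\alpha=\frac25$ and $\delta=\frac1{50}$, let $X$ be the space of continuous functions for which
\begin{align*}
\|\varphi\|_X:=\sup_{x}\frac{|\varphi(x)|}{\ell(x)^{2/(p+3)}}+\sup_{0<|x-y|\le1}\frac{|\varphi(x)-\varphi(y)|}{\<x\>^{\delta}|x-y|^{\alpha}}<\infty .
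\end{align*}
This norm is lower semicontinuous on $C(\R;\C)$. We fix an even function $0\le\eta\in C_c^\infty(-1,1)$ with integral one, and set $\eta_\epsilon=\epsilon^{-1}\eta(\cdot/\epsilon)$.

For $b\in\R$, the operator
\[
\mathsf H_b=-\frac12\Delta_z+\frac{1+b}2|z|^2+\frac{|z|^{p+1}}{p+1}\quad\text{on }L^2(\R^2)
\]
has compact resolvent. Its lowest eigenvalue $e(b)$ is simple and concave in $b$, with a positive radial normalized eigenfunction $\psi_b$. The ground state diffusion of $\mathsf H_b$ is the diffusion with generator $\frac12\Delta+\nabla\log\psi_b\cdot\nabla$. The Gibbs measure $\mu$, which is \eqref{formal} with $h=0$, is the law of the stationary ground state diffusion of $\mathsf H_0$, indexed by $x\in\R$. By the Feynman--Kac formula (see, e.g., \cite{Si79}), $\mu$ is the weak limit of the periodic Gibbs measures $\mu_L$. Here $\mu_L$ has density proportional to $\exp(-\frac1{p+1}\int|\varphi|^{p+1})$ with respect to the Gaussian measure whose Cameron--Martin space is $H^1(\R/2\pi L\mathbb Z)$.

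We use the two main theorems of \cite{BS25} in the following form. The second is stated there for $\mu_L$, uniformly in $L$, and passes to the weak limit.

\begin{prop}[\cite{BS25}]\label{prop-BS}
Let $3\le p\le5$.
\begin{enumerate}[(i)]
\item On some probability space with measure $\P$, there is a random function $u\in C(\R^2;\C)$ which solves the equation in \eqref{NLS} in the sense of distributions, and such that $u(t)$ has law $\mu$ for every $t\in\R$.
\item For all $R\ge10$ and $\lambda\ge1$,
\begin{align}\label{tail}
\mu\Big(\|\varphi\|_{L^\infty(-R,R)}>C(\log R+\lambda)^{\frac2{p+3}}\Big)\le Ce^{-c\lambda}.
\end{align}
\end{enumerate}
\end{prop}

For a bounded, compactly supported real function $g$, put $M_g(\varphi)=\frac12\int g|\varphi|^2dx$. If $h\ge0$ is bounded and compactly supported, we define
\[
\nu_h=Z_h^{-1}e^{-M_h}\mu,\qquad Z_h=\int e^{-M_h}d\mu,
\]
and we denote the expectation under $\nu_h$ by $\E_h$. In particular $\E_0$ refers to $\mu$. General profiles are subject to the following condition.

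\begin{ap}\label{ap-h}
The function $h$ is measurable, $0\le h\le K$ for some constant $K$, and $\omega_h(1)<\infty$.
\end{ap}

\begin{df}\label{df-loc}
An approximating sequence for $h$ is a sequence of compactly supported functions $0\le h_n\le K$ such that $h_n=h$ on $[-n,n]$ and
\[
\Omega(T):=\limsup_{n\to\infty}\omega_{h_n}(T)<\infty\qquad\text{for all }T>0.
\]
A local Gibbs state with profile $h$ is a weak limit point of $(\nu_{h_n})$ for such a sequence.
\end{df}

Note that $\omega_h(T)\le\lceil T\rceil\omega_h(1)$. Under Assumption \ref{ap-h} there are two natural choices. The first is $h_n=\chi(\cdot/n)h$, where $\chi\in C_c^\infty(\R;[0,1])$ equals one on $[-1,1]$. The second is $h_n=\mathbb I_{[-n,n]}h$. The triangle inequality gives, respectively,
\begin{align}\label{cutoffs}
\Omega(T)\le\omega_h(T)\qquad\text{and}\qquad\Omega(T)\le\omega_h(T)+K\sqrt{2T}.
\end{align}
Limit points exist by Corollary \ref{cor-X} below. Our results hold for each of them, so we do not need to discuss their uniqueness.

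\subsection{Tail estimates}

In the rest of this section, $h\ge0$ is bounded and compactly supported, and no constant depends on $h$. We begin by showing that such a profile can only decrease the modulus of the field.

\begin{lm}\label{lm-dom}
Let $G$ be a bounded continuous function of the path $|\varphi|$ which is nondecreasing for the pointwise order. Then $\E_hG\le\E_0G$.
\end{lm}

\begin{proof}
Since $\psi_0$ is radial, $r=|\varphi|$ is a one-dimensional diffusion under $\mu$. Two copies started at ordered points stay ordered if they are glued at their first meeting, so the transition kernel of $r$ is stochastically monotone. Let $x_1<\dots<x_m$. Using successive quantile functions, we can realize $(r(x_1),\dots,r(x_m))$ as a nondecreasing function of $m$ independent uniform variables. By the Harris inequality \cite{Ha60}, a nondecreasing and a nonincreasing function of this vector are nonpositively correlated.

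We apply this to $G$ and $e^{-M_h}$, with $r$ replaced by its piecewise linear interpolant, extended by constants. Refining and enlarging the grid gives $\E_0[Ge^{-M_h}]\le\E_0[G]Z_h$.
\end{proof}

By monotone convergence, the lemma extends to increasing limits of nonnegative functions of this kind.

\begin{prop}\label{prop-exp}
If $0\le g\le A$ has compact support, then
\[
\E_h\exp\Big(\int g|\varphi|^2dx\Big)\le\exp\big(C(A)\|g\|_{L^1}\big).
\]
\end{prop}

\begin{proof}
By Lemma \ref{lm-dom} we may take $h=0$. Suppose first that $g$ takes the values $s_j\in[0,A]$ on consecutive intervals of lengths $d_j$. By the Feynman--Kac formula, the expectation equals
\[
\Big(\psi_0,\prod_je^{-d_j(\mathsf H_{-2s_j}-e(0))}\psi_0\Big)_{L^2}\le\exp\Big(\sum_jd_j\big(e(0)-e(-2s_j)\big)\Big).
\]
Concavity gives $e(0)-e(-2s)\le C(A)s$ on $[0,A]$. The general case follows by approximation in $L^1$ and Fatou's lemma.
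\end{proof}

The next lemma collects standard consequences of the form of \eqref{formal}. Its proof is in the appendix. For a real quadratic form $Q$ which is continuous on $C(I;\C)$ for a compact interval $I$, we set
\[
\gamma_Q(\varphi)=\sup\{|DQ(\varphi)f|:\ \|f\|_{H^1(\R)}\le1\}.
\]
We also write $\varphi[f]=\int\varphi f\,dx$.

\begin{lm}\label{lm-conv}
The following statements hold.
\begin{enumerate}[(i)]
\item For $q\ge1$, $\E_h|\varphi(x)|^q\le C(q)$ and $\E_h|\varphi(x)-\varphi(y)|^q\le C(q)|x-y|^{q/2}$.
\item For $Q$ as above, $\E_h\exp(Q-\E_hQ)\le\E_h\exp(2\gamma_Q^2)$.
\item For real $f,g\in C_c^\infty(\R)$,
\begin{align}\label{ibp}
\E_h\Big[\big(-\varphi''+(1+h)\varphi+F(\varphi)\big)[f]\;\overline{\varphi[g]}\Big]=2\int fg\,dx .
\end{align}
\end{enumerate}
\end{lm}

\begin{cor}\label{cor-X}
For every $q\ge1$, it holds that $\E_h\|\varphi\|_X^q\le C(q)$.
\end{cor}

\begin{proof}
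Apply \eqref{tail} with $R=2^j$ and with $\lambda+j$ in place of $\lambda$, and sum over $j\ge4$. This shows that the first term of $\|\varphi\|_X$ is at most $C(1+\lambda)^{2/(p+3)}$ outside a set of $\mu$-measure $Ce^{-c\lambda}$. Lemma \ref{lm-dom} transfers the resulting moment bounds to $\nu_h$.

By Lemma \ref{lm-conv}(i) and Kolmogorov's criterion, the $C^\alpha$-seminorm on $[k,k+2]$ has moments of all orders, uniformly in $k\in\mathbb Z$. Since $\sum_k\<k\>^{-\delta q}<\infty$ for large $q$, the second term also has bounded moments.
\end{proof}

\subsection{Concentration of the mass and of the current}

The mass current $\Im(\bar\varphi\varphi')$ is not defined pointwise, so we regularize it. With $\varphi_\epsilon=\eta_\epsilon*\varphi$, let
\[
J_g^\epsilon(\varphi)=\int g\,\Im(\bar\varphi_\epsilon\,\partial_x\varphi_\epsilon)\,dx .
\]
The point of the next estimates is that they involve $L^2$-norms of $g$ and do not depend on $\epsilon$.

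\begin{prop}\label{prop-conc}
Let $g$ be real and compactly supported.
\begin{enumerate}[(i)]
\item If $|g|\le A$, then $\E_h\exp(M_g-\E_hM_g)\le\exp\big(C(A)\|g\|_{L^2}^2\big)$.
\item If $g\in C^1$ and $|g|+|g'|\le A$, then $\E_h\exp(J_g^\epsilon)\le\exp\big(C(A)\|g\|_{H^1}^2\big)$.
\end{enumerate}
\end{prop}

\begin{proof}
For $Q=M_g$ we have $\gamma_Q^2\le\int g^2|\varphi|^2dx$. Hence (i) follows from Lemma \ref{lm-conv}(ii) and Proposition \ref{prop-exp}.

For $Q=J_g^\epsilon$, the invariance of $\nu_h$ under complex conjugation gives $\E_hQ=0$. An integration by parts yields
\[
DQ(\varphi)f=2\int g\,\Im(\bar\varphi_\epsilon\partial_xf_\epsilon)\,dx+\int g'\,\Im(\bar\varphi_\epsilon f_\epsilon)\,dx .
\]
By the Cauchy--Schwarz and Jensen inequalities,
\[
\gamma_Q^2\le\int\big(4g^2+|g'|^2\big)|\varphi_\epsilon|^2dx\le\int\Big(\eta_\epsilon*\big(4g^2+|g'|^2\big)\Big)|\varphi|^2dx .
\]
The last weight is at most $4A^2$ and has integral at most $4\|g\|_{H^1}^2$. We conclude as before.
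\end{proof}

\section{Transport of local Gibbs states}

For compactly supported $h$, the measure $\nu_h$ is absolutely continuous with respect to $\mu$, so its evolution is obtained by reweighting the equilibrium process. The density $d\nu_h/d\mu$ degenerates as the support of $h$ grows. In this section we prove an estimate that does not. We start with the local conservation of mass.

\begin{lm}\label{lm-mass}
Let $u\in C(\R^2;\C)$ be a distributional solution and let $g\in C_c^\infty(\R)$ be real. Then, for all $s,t\in\R$,
\[
M_g(u(t))-M_g(u(s))=\lim_{\epsilon\to0}\int_s^tJ^\epsilon_{g'}(u(\tau))\,d\tau .
\]
\end{lm}

\begin{proof}
The function $u_\epsilon=\eta_\epsilon*u$ satisfies $\bi\partial_tu_\epsilon+\partial_x^2u_\epsilon=\eta_\epsilon*F(u)$ classically. Therefore
\[
\frac d{dt}M_g(u_\epsilon)=J_{g'}^\epsilon(u)+\int g\,\Im\big(\bar u_\epsilon\,(\eta_\epsilon*F(u))\big)dx .
\]
Since $u$ is continuous and $\Im(\bar uF(u))=0$, the last term tends to zero locally uniformly in time.
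\end{proof}

Let $u$ be the process of Proposition \ref{prop-BS}(i). For compactly supported $h\ge0$ and $s\in\R$, define
\[
d\P^h_s=Z_h^{-1}e^{-M_h(u(s))}\,d\P,
\]
with expectation $\E^h_s$. Under $\P_s^h$, the function $u$ is still a solution and $u(s)$ has law $\nu_h$.

\begin{prop}\label{prop-trans}
Let $0\le h\le K$ be compactly supported, $1<q<\infty$ and $T\ge1$. For every Borel function $G\ge0$ and every $|t|\le T$,
\begin{align}\label{trans}
\E^h_0\big[G(u(t))\big]\le\exp\big(C(q,K)\,\omega_h(T)^2\big)\,\|G\|_{L^{q'}(\nu_h)} .
\end{align}
\end{prop}

\begin{proof}
We write $\omega=\omega_h(T)$ and let constants depend on $q$ and $K$. For $s,t\in[-T,T]$, put
\[
R_{s,t}=\frac{d\P_s^h}{d\P_t^h}=\exp\big(M_h(u(t))-M_h(u(s))\big),\qquad S=\sup_{s,t\in[-T,T]}\E_t^h\big[R_{s,t}^q\big].
\]
Since $M_h\ge0$, we have $S\le Z_h^{-1}\E_0\exp((q-1)M_h)$, which is finite by Proposition \ref{prop-exp}. By H\"older's inequality, for all $s,t\in[-T,T]$ and $G\ge0$,
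\begin{align}\label{holder}
\E_s^h\big[G(u(t))\big]=\E_t^h\big[G(u(t))R_{s,t}\big]\le S^{1/q}\|G\|_{L^{q'}(\nu_h)} .
\end{align}
It remains to prove that $S\le e^{C\omega^2}$.

Split $h=g_1+g_2$ with $g_1=\eta_T*h\in C_c^\infty(\R)$. The derivatives of $\eta_T$ have integral zero, so Minkowski's inequality gives, for $j=1,2$,
\begin{align}\label{split}
\|g_2\|_{L^\infty}\le K,\quad\|g_2\|_{L^2}\le\omega,\quad T^j\|g_1^{(j)}\|_{L^\infty}\le C,\quad T^j\|g_1^{(j)}\|_{L^2}\le C\omega .
\end{align}
Let $\overline M=M_{g_2}-\E_hM_{g_2}$. The subtracted constant cancels in $R_{s,t}$, and H\"older's inequality yields $\E_t^h[R_{s,t}^q]\le(I_1I_2I_3)^{1/3}$, where
\begin{gather*}
I_1=\E_t^he^{3q\overline M(u(t))},\qquad I_2=\E_t^he^{-3q\overline M(u(s))},\\
I_3=\E_t^he^{3q(M_{g_1}(u(t))-M_{g_1}(u(s)))}.
\end{gather*}
By \eqref{holder}, \eqref{split} and Proposition \ref{prop-conc}(i) with $g=\pm3qq'g_2$, both $I_1$ and $I_2$ are at most $S^{1/q}e^{C\omega^2}$.

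For $I_3$, we use Lemma \ref{lm-mass}, Fatou's lemma, Jensen's inequality for the time average, and then \eqref{holder}:
\begin{align*}
I_3&\le\liminf_{\epsilon\to0}\sup_{|\tau|\le T}\E_t^h\exp\big(3q(t-s)J^\epsilon_{g_1'}(u(\tau))\big)\\
&\le S^{1/q}\sup_{\epsilon>0}\big(\E_h\exp(J_g^\epsilon)\big)^{1/q'},\qquad g=3qq'(t-s)g_1' .
\end{align*}
Since $|t-s|\le2T$ and $T\ge1$, \eqref{split} gives $|g|+|g'|\le C$ and $\|g\|_{H^1}\le C\omega$. Proposition \ref{prop-conc}(ii) then shows that $I_3\le S^{1/q}e^{C\omega^2}$.

Altogether $S\le S^{1/q}e^{C\omega^2}$. As $S$ is finite, we obtain $S\le e^{Cq'\omega^2}$. Now \eqref{trans} follows from \eqref{holder}.
\end{proof}

\section{Difference estimate and uniqueness}

The arguments of this section are deterministic. We work in the following class.

\begin{df}
We denote by $\mathcal U$ the set of all $u\in C(\R^2;\C)$ that solve $\bi\partial_tu+\partial_x^2u=F(u)$ in the sense of distributions and satisfy
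\[
\int_{-T}^T\|u(t)\|_X^{2p}\,dt<\infty\qquad\text{for all }T>0 .
\]
\end{df}

Fix a real even Schwartz function $k$ with integral one and with compactly supported Fourier transform. Let $P_N$ be the convolution with $Nk(N\cdot)$. The following bounds are proved in the appendix. The last one is a commutator estimate of the type used in \cite{CET94}.

\begin{lm}\label{lm-PN}
For $\varphi\in X$, $N\ge1$ and $x\in\R$,
\begin{align*}
|P_N\varphi(x)|&\le C\|\varphi\|_X\,\ell(x)^{\frac2{p+3}},\qquad|P_NF(\varphi)(x)|\le C\|\varphi\|_X^p\,\ell(x)^2,\\
|\varphi(x)-P_N\varphi(x)|&+N^{-2}|\partial_x^2P_N\varphi(x)|\le C\|\varphi\|_X\<x\>^\delta N^{-\alpha},\\
|P_NF(\varphi)(x)&-F(P_N\varphi(x))|\le C\|\varphi\|_X^p\,\ell(x)\<x\>^{2\delta}N^{-2\alpha}.
\end{align*}
\end{lm}

Let $u\in\mathcal U$. For $\zeta\in C_c^\infty(\R)$ and all $s,t$, the equation gives
\[
u(t)[\zeta]-u(s)[\zeta]=\bi\int_s^t\big(u(\tau)[\zeta'']-F(u(\tau))[\zeta]\big)d\tau .
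\]
Since $u(s)\in X$ for almost every $s$, every $u(t)$ is a tempered distribution, and the identity extends to Schwartz functions $\zeta$. Hence $P_Nu(t,x)$ is defined for all $t$, is absolutely continuous in $t$, and satisfies
\begin{align}\label{PN-eq}
\bi\partial_tP_Nu+\partial_x^2P_Nu=P_NF(u).
\end{align}

\begin{prop}\label{prop-uniq}
If $u,v\in\mathcal U$ and $u(t_0)=v(t_0)$ for some $t_0$, then $u=v$.
\end{prop}

\begin{proof}
For $R\ge3$, set
\[
W=P_R(u-v),\qquad\sigma(x)=\<x/R\>^{-4},\qquad m(t)=\int\sigma|W(t)|^2dx,
\]
and let $a(t)=1+\|u(t)\|_X+\|v(t)\|_X$. By \eqref{PN-eq} and Lemma \ref{lm-PN},
\[
\bi\partial_tW+\partial_x^2W=F(P_Ru)-F(P_Rv)+\mathcal E,\qquad|\mathcal E|\le Ca^p\ell(x)\<x\>^{2\delta}R^{-2\alpha}.
\]
The function $m$ is absolutely continuous, and for almost every $t$,
\[
m'=2\int\sigma'\Im(\bar W\partial_xW)\,dx+2\int\sigma\Im\Big(\bar W\big(F(P_Ru)-F(P_Rv)+\mathcal E\big)\Big)dx .
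\]
We estimate the three contributions in turn.

The Fourier transform of $W$ is supported in $|\xi|\le CR$. Hence $\partial_xW$ is the convolution of $W$ with $R^2\tilde k(R\cdot)$ for a fixed Schwartz function $\tilde k$. Since $\sigma(x)\le C\sigma(x-y)\<Ry\>^4$, Young's inequality gives
\[
\|\sigma^{1/2}\partial_xW\|_{L^2}\le CR\|\sigma^{1/2}W\|_{L^2}.
\]
As $|\sigma'|\le2\sigma/R$, the first integral is bounded by $Cm$.

The condition $p\le5$ means that $2(p-1)/(p+3)\le1$. Lemma \ref{lm-PN} therefore gives
\[
|F(P_Ru)-F(P_Rv)|\le Ca^{p-1}\ell(x)|W| .
\]
The region $|x|\le R^2$ contributes at most $Ca^{p-1}(\log R)\,m$. On the remaining region we use $|W|^2\le Ca^2\ell(x)$, so its contribution is at most
\[
Ca^{p+1}\int_{|x|>R^2}R^4|x|^{-4}\ell(x)^2dx\le Ca^{p+1}R^{-1}.
\]

Finally, $\int\sigma|\mathcal E|^2dx\le Ca^{2p}R^{1-4\alpha+5\delta}=Ca^{2p}R^{-1/2}$.

We conclude that
\[
|m'|\le C_0a^{p-1}(\log R)\,m+C_0a^{2p}R^{-1/2},
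\]
with $C_0$ independent of $R$. Choose an open interval $I\ni t_0$ so short that $C_0\int_Ia^{p-1}dt\le\frac14$. Since $m(t_0)=0$, Gronwall's inequality yields
\[
\sup_{t\in I}m(t)\le C_0R^{-1/4}\int_Ia^{2p}dt .
\]
Letting $R\to\infty$ gives $u(t)=v(t)$ for almost every $t\in I$, and then for all $t\in I$ by continuity. Thus the set of times at which $u$ and $v$ agree is open. It is also closed and nonempty, so it is $\R$.
\end{proof}

\begin{cor}\label{cor-flow}
The set $\Sigma=\{u(0):u\in\mathcal U\}$ is a Borel subset of $C(\R;\C)$. The formula $\Phi_t(u(0))=u(t)$, $u\in\mathcal U$, defines a group of Borel bijections of $\Sigma$.
\end{cor}

\begin{proof}
Distributional solutions form a closed subset of $C(\R^2;\C)$, and the integrals in the definition of $\mathcal U$ are lower semicontinuous. Hence $\mathcal U$ is Borel. The continuous map $u\mapsto u(0)$ is injective on $\mathcal U$ by Proposition \ref{prop-uniq}. By the Lusin--Souslin theorem \cite[Section 15.A]{Ke95}, its image and its inverse are Borel. The group property holds because $\mathcal U$ is invariant under time translations.
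\end{proof}

\section{Global well-posedness and quasi-invariance}

The set $\Sigma$ and the flow $\Phi_t$ do not depend on the profile. We now remove the cutoff on $h$ and show that $\Sigma$ carries every local Gibbs state.

\subsection{Construction of the dynamics}

\begin{tm}\label{tm-main}
Let $3\le p\le5$ and let Assumption \ref{ap-h} hold. Let $\nu$ be a local Gibbs state with profile $h$, and let $\Omega$ be as in Definition \ref{df-loc}.
\begin{enumerate}[(i)]
\item It holds that $\nu(\Sigma)=1$. That is, for $\nu$-almost every $\varphi$, Eq. \eqref{NLS} has exactly one global solution in $\mathcal U$. Moreover,
\[
\sup_{|t|\le T}\int\|\Phi_t\varphi\|_X^q\,\nu(d\varphi)<\infty\qquad\text{for all }T,q<\infty .
\]
\item The law $\nu^t$ of $\Phi_t\varphi$ is equivalent to $\nu$. For $1<q<\infty$, $T\ge1$ and $|t|\le T$,
\begin{align}\label{density}
\Big\|\frac{d\nu^t}{d\nu}\Big\|_{L^q(\nu)}\le\exp\big(C(q,K)\,\Omega(T)^2\big).
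\end{align}
\end{enumerate}
\end{tm}

\begin{proof}
Pass to a subsequence along which $\nu_{h_n}\to\nu$, and let $\Pi_n$ be the law of $u$ under $\P_0^{h_n}$. We have $\sup_n\omega_{h_n}(T)<\infty$. Proposition \ref{prop-trans} and Corollary \ref{cor-X} therefore give
\begin{align}\label{unif}
\sup_n\sup_{|t|\le T}\int\|u(t)\|_X^q\,d\Pi_n<\infty\qquad\text{for all }T,q<\infty .
\end{align}
In particular, $\Pi_n(\mathcal U)=1$.

We claim that $(\Pi_n)$ is tight on $C(\R^2;\C)$. Spatial increments are controlled by \eqref{unif}. For $0<t-s\le1$, take $N=(t-s)^{-1/2}$. By \eqref{PN-eq},
\begin{align*}
|u(t,x)-u(s,x)|\le{}&|(1-P_N)u(t,x)|+|(1-P_N)u(s,x)|\\
&+\int_s^t\big(|\partial_x^2P_Nu(\tau,x)|+|P_NF(u)(\tau,x)|\big)d\tau .
\end{align*}
By Lemma \ref{lm-PN} and \eqref{unif}, the $L^q(\Pi_n)$-norm of the right-hand side is at most
\[
C\big(N^{-\alpha}+(t-s)N^{2-\alpha}\big)\le C(t-s)^{\alpha/2}.
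\]
This bound is uniform in $n$ and in $(s,t,x)$ in a compact set. As $q$ is arbitrary, Kolmogorov's criterion proves the claim.

Let $\Pi$ be a limit point. It is carried by the closed set of distributional solutions, and $u(0)$ has law $\nu$ under $\Pi$. By lower semicontinuity, the bound \eqref{unif} holds for $\Pi$, so $\Pi(\mathcal U)=1$. Hence $\nu(\Sigma)=1$, and $\Pi$ is the law of the trajectory $t\mapsto\Phi_t\varphi$ under $\nu$. This proves (i).

Passing to the limit in \eqref{trans}, we find that, for every bounded continuous $G$,
\[
\int|G|\,d\nu^t\le\exp\big(C(q,K)\,\Omega(T)^2\big)\|G\|_{L^{q'}(\nu)} .
\]
By duality, $\nu^t\ll\nu$ and \eqref{density} holds. Applying $\Phi_t$ to the relation $\nu^{-t}\ll\nu$ gives $\nu\ll\nu^t$.
\end{proof}

\subsection{Behavior out of equilibrium}

Write $\rho_t=d\nu^t/d\nu$ and $\operatorname{Ent}(\nu^t|\nu)=\int\rho_t\log\rho_t\,d\nu$. The density bound controls the entropy production.

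\begin{cor}\label{cor-ent}
Under the conditions of Theorem \ref{tm-main}, the following statements hold.
\begin{enumerate}[(i)]
\item Suppose that $h$ has bounded variation and that $\nu$ is obtained from either cutoff in \eqref{cutoffs}. Then $\operatorname{Ent}(\nu^t|\nu)\le C(h)(1+|t|)$.
\item Suppose that $h=H(\cdot/L)$ with $0\le H\le K$ and $H'\in L^2(\R)$, and that $\nu$ is obtained from the smooth cutoff. Then $\operatorname{Ent}(\nu^t|\nu)\le C(H)(1+t^2)/L$.
\end{enumerate}
\end{cor}

\begin{proof}
By Jensen's inequality, $\operatorname{Ent}(\nu^t|\nu)\le\log\int\rho_t^2\,d\nu$. In case (i) we have $\omega_h(T)^2\le KT\operatorname{Var}(h)$, and in case (ii) we have $\omega_h(T)^2\le T^2\|H'\|_{L^2}^2/L$. Now apply \eqref{cutoffs} and \eqref{density} with $q=2$ and $T=\max(1,|t|)$.
\end{proof}

By Pinsker's inequality, (ii) shows that a slowly varying local equilibrium stays close to its initial state in total variation for $|t|\ll L^{1/2}$. Our last result confirms that Theorem \ref{tm-main} concerns states which are out of equilibrium.

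\begin{tm}\label{tm-noneq}
Let the conditions of Theorem \ref{tm-main} hold.
\begin{enumerate}[(i)]
\item If $\nu^t=\nu$ for all $t$, then $h$ is almost everywhere constant.
\item Let $h$ be the domain wall \eqref{wall} and $h_n=\mathbb I_{[-n,n]}h$. Then $(\nu_{h_n})$ converges, and its limit is singular with respect to every translation invariant probability measure on $C(\R;\C)$.
\end{enumerate}
\end{tm}

\begin{proof}
(i) By the uniform moment bounds, \eqref{ibp} holds under $\nu$, and the covariance
\[
\Gamma(x,y)=\int\varphi(x)\overline{\varphi(y)}\,d\nu
\]
is continuous. If $\Gamma(y,y)=0$, then $\varphi(y)=0$ almost surely. Letting $g$ tend to the Dirac mass at $y$ in \eqref{ibp} would then give $f(y)=0$ for every $f$, which is absurd. Hence $\Gamma$ does not vanish in a neighborhood of the diagonal.

Let $u(t)=\Phi_t\varphi$, so that $\frac d{dt}u(t)[f]=-\bi(-\partial_x^2u+F(u))[f]$. The continuity of $u$ and the moment bounds of Theorem \ref{tm-main}(i) allow us to differentiate under the expectation. Using \eqref{ibp} and its complex conjugate, we obtain
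\[
\frac d{dt}\Big|_{t=0}\int u(t)[f]\,\overline{u(t)[g]}\,d\nu=\bi\iint\big(h(x)-h(y)\big)\Gamma(x,y)f(x)g(y)\,dx\,dy .
\]
If $\nu$ is invariant, this vanishes for all $f$ and $g$. Thus $h(x)=h(y)$ for almost all $(x,y)$ near the diagonal, and $h$ is constant.

(ii) The operators $\mathsf H_{b_\pm}$ have a spectral gap, so $e^{-n(\mathsf H_{b_\pm}-e(b_\pm))}\psi_0$ converges in $L^2$ to a positive multiple of $\psi_{b_\pm}$. By the Feynman--Kac formula, $\nu_{h_n}$ converges to the following law. The value $\varphi(0)$ has density proportional to $\psi_{b_-}\psi_{b_+}$. Given $\varphi(0)$, the processes $(\varphi(\pm x))_{x\ge0}$ are independent ground state diffusions of $\mathsf H_{b_\pm}$.

By the ergodic theorem, almost surely,
\[
\lim_{R\to\infty}\frac1R\int_0^R|\varphi(\pm x)|^2dx=\int|z|^2\psi_{b_\pm}^2\,dz=2e'(b_\pm).
\]
Second order perturbation theory gives $e''(b)<0$, because $|z|^2\psi_b$ is not a multiple of $\psi_b$. Hence the two limits differ. Under a translation invariant measure they agree almost surely, by Birkhoff's theorem.
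\end{proof}

\begin{rk}\label{rk-open}
The restriction $p\le5$ enters through Proposition \ref{prop-BS}(i) and Section 4, while the proof of Proposition \ref{prop-trans} needs only a continuous equilibrium process. Two natural cases are not settled here. If the temperature or the mean velocity differs at the two ends, the mass current must be replaced by the energy or momentum current. These are more singular, and Proposition \ref{prop-conc} does not apply to them. If $h$ is periodic and not constant, then $\omega_h(1)=\infty$ and the estimate \eqref{trans} is no longer uniform in the volume.
\end{rk}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lm-conv}]
Take $L$ so large that the support of $h$ lies in one period, and let $\nu_{h,L}$ be the probability measure proportional to $e^{-M_h}\mu_L$. It is the weak limit of its Fourier truncations. Each truncation has a density $e^{-V}$, with $V$ even and convex, with respect to a Gaussian measure whose Cameron--Martin norm is the $H^1$-norm.

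For such measures, the moments of order $q\ge1$ of a linear functional are bounded by the Gaussian ones \cite[Theorem 5.1]{BL76}. Moreover, the Bakry--\'Emery criterion \cite{BE85} gives the logarithmic Sobolev inequality
\begin{align}\label{lsi}
\E\big[G^2\log G^2\big]-\E[G^2]\log\E[G^2]\le2\,\E|\nabla G|^2,
\end{align}
where $|\nabla G|=\sup\{|DG\,f|:\|f\|_{H^1}\le1\}$. We use it for bounded smooth functions $G$ of finitely many values $\varphi(x_j)$ with bounded derivatives. Both facts pass to $\nu_{h,L}$. Gaussian integration by parts gives \eqref{ibp} for $\nu_{h,L}$.

Now let $L\to\infty$. Since $e^{-M_h}$ is bounded and continuous, $\nu_{h,L}\to\nu_h$ weakly. The periodic Green function of $1-\partial_x^2$, which determines both the Gaussian moments and $|\nabla G|$, converges locally uniformly to $\frac12e^{-|x-y|}$. Hence (i) and \eqref{lsi} hold under $\nu_h$. The uniform moment bounds allow us to pass to the limit in \eqref{ibp}, which proves (iii).

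By \cite[Theorem 2.1]{BG99}, the inequality \eqref{lsi} implies
\[
\E_h\exp(G-\E_hG)\le\E_h\exp\big(|\nabla G|^2\big).
\]
By truncation, this holds for every quadratic function $G$ of finitely many values of $\varphi$. We take $G=Q\circ\mathcal I_m$, where $\mathcal I_m$ is the piecewise linear interpolation on the grid $m^{-1}\mathbb Z$. Since $\|\mathcal I_mf\|_{H^1}\le(1+m^{-1})\|f\|_{H^1}$, we have $|\nabla G|^2\le2\gamma_Q(\mathcal I_m\varphi)^2$ for $m\ge3$.

Both $|Q(\mathcal I_m\varphi)|$ and $\gamma_Q(\mathcal I_m\varphi)^2$ are bounded by a multiple of $\|\varphi\|^2_{L^\infty(I')}$, for a fixed compact interval $I'$. This variable has exponential moments of all orders under $\nu_h$, by \eqref{tail}, the inequality $(p+3)/2>2$ and $\nu_h\le Z_h^{-1}\mu$. Dominated convergence as $m\to\infty$ gives (ii).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm-PN}]
We have $\ell(x-y)\le2\ell(x)\ell(y)$ and $2p/(p+3)\le2$. This gives the first two bounds. Treating $|y|\le1$ and $|y|>1$ separately, we also find that
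\begin{align}\label{incr}
|\varphi(x-y)-\varphi(x)|\le C\|\varphi\|_X\<x\>^\delta|y|^\alpha\qquad\text{for all }x,y\in\R .
\end{align}
The third bound follows from \eqref{incr}, because $\int k=1$ and $\int k''=0$.

For the last bound, put $z=P_N\varphi(x)$ and $w=\varphi(x-y)$. By Taylor's formula, \eqref{incr} and the third bound,
\begin{align*}
|F(w)-F(z)-DF(z)(w-z)|&\le C(|w|+|z|)^{p-2}|w-z|^2\\
&\le C\|\varphi\|_X^p\,\ell(x)\ell(y)\<x\>^{2\delta}\big(|y|^{\alpha}+N^{-\alpha}\big)^2,
\end{align*}
where we used $2(p-2)/(p+3)\le1$. Now integrate against $Nk(Ny)\,dy$. The linear term vanishes, since $k$ is real and has integral one. The remainder is at most $C\|\varphi\|_X^p\ell(x)\<x\>^{2\delta}N^{-2\alpha}$, which completes the proof.
\end{proof}

\end{document}
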